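\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Seq}{\mathcal S_{\rm eq}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Global wellposedness and instability for the Zakharov--Kuznetsov equation on $\R\times\T$: the threshold $3/10$}
\author{Claude}
\date{Autonomous unpublished manuscript}

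\begin{document}
\maketitle

\begin{abstract}
We prove that the Zakharov--Kuznetsov equation on the cylinder is globally and unconditionally wellposed in $H^s$ for $s>3/10$. The previous ranges were $s>3/4$ locally and $s>11/13$ globally in time. The exponent is sharp in two senses. Above $3/10$ the flow is H\"older continuous in weaker norms, and uniqueness persists under a force in $L^1_tH^s$. Below $3/10$ both properties fail. The positive result rests on a Loomis--Whitney estimate on $\R\times\Z$ and short-time energy estimates. The negative results come from an exponential instability produced by a double eigenvalue of a matrix Schr\"odinger operator.
\end{abstract}

\section{Introduction}

\subsection{Historical background}

We study real-valued solutions of
\begin{equation}\label{ZK}
u_t+\p_x\Delta u=\tfrac12\p_x(u^2)+F,\qquad u(0)=u_0\in H^s(\R\times\T),
\end{equation}
where $F=0$ unless a force is mentioned. The linear group $S(t)$ has symbol $e^{it\phi}$, with $\phi(\xi,n)=\xi(\xi^2+n^2)$. The equation models ion-acoustic waves in a magnetized plasma \cite{ZK}. It conserves the mass $\int u^2$ and the energy $\frac12\int|\nabla u|^2+\frac16\int u^3$.

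On $\R^2$, wellposedness was proved in $H^1$ by Faminskii \cite{Fa}, for $s>1/2$ by Gr\"unrock and Herr \cite{GH} and Molinet and Pilod \cite{MP}, and for $s>-1/4$ by Kinoshita \cite{Ki}. On $\T^2$, Kinoshita and Schippa \cite{KS} reached $s>1$.

On the cylinder, local wellposedness was obtained for $s>3/2$ by Linares, Pastor and Saut \cite{LPS}, for $s\ge1$ in \cite{MP}, and for $s>9/10$ by Osawa \cite{Os}. The work closest to ours is that of Cao-Labora \cite{CL}. It covers $s>3/4$, and $s>1/2$ under a vanishing condition at $\xi=0$, and shows that Picard iteration cannot go further in either case. Global wellposedness is known in $H^1$ \cite{MP}, for $s>29/31$ by Osawa and Takaoka \cite{OT}, and for $s>11/13$ by Nowicki-Koth \cite{NK}. To our knowledge, \cite{CL} and \cite{NK} are the best results to date.

\subsection{Wellposedness result}

Solutions are understood in the sense of distributions.

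\begin{theorem}\label{th:main}
Let $3/10<s<1$.
\begin{enumerate}
\item[(i)] For each $u_0\in H^s(\R\times\T)$, equation \eqref{ZK} has a solution $u\in C(\R;H^s)$. Its mass is conserved and its $H^s$ norm grows at most polynomially. The map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$ for every $T$.
\item[(ii)] Any two solutions $u,u'\in L^\infty([0,T];H^s)$ with the same force $F\in L^1([0,T];H^s)$ satisfy
\begin{equation}\label{Lip}
\|u-u'\|_{L^\infty H^{-1/2}}\le C\|u(0)-u'(0)\|_{H^{1/10}},
\end{equation}
where $C$ depends only on $s$, $T$ and the norms of $u,u',F$. In particular, uniqueness is unconditional.
\end{enumerate}
\end{theorem}

No low-frequency condition is imposed. For $s\geq1$, existence and continuity are known \cite{MP}, and (ii) gives unconditional uniqueness. Interpolating \eqref{Lip} shows that, on bounded subsets of $H^s$, the flow is H\"older continuous in $H^{s'}$ for every $s'<s$.

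\subsubsection*{Outline of the obstructions and the proof}

The obstruction found in \cite{CL} is the triad $(0,2k)$, $(\pm k,-k)$. Heuristically, the first wave acts on the other two as a Hermitian potential in a Schr\"odinger equation. A potential of $L^2$ size $k^{-s}$ traps waves on the length $k^{2s/3}$ and turns their phase at the rate $L=k^{1-4s/3}$. Solutions therefore resemble free waves only for times $1/L$, and we use frequency-dependent time intervals as in \cite{IKT}. Summing energy estimates over these intervals costs at best $L^{1/2}$, while the extra factor of $u$ gains $k^{-s}$. These balance at $s=3/10$.

Three ingredients are needed to reach this value.
\begin{itemize}
\item A trilinear estimate with essentially no loss from the sum over periodic frequencies. It is of nonlinear Loomis--Whitney type \cite{BCW,BHT}. We use the factorization of the transversality determinant from \cite{Ki} and a Cauchy--Schwarz argument as in \cite{KS}. See \cite{KSS} for related estimates for KP-I on the cylinder.
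\item An estimate for differences in a truncation of the symplectic norm $\dot H^{-1/2}_xL^2_y$, in which the action of the potential cancels. This type of norm is familiar from the Benjamin--Ono equation \cite{IT}. As in \cite{MV}, the auxiliary norms are controlled by $L^\infty H^s$ alone.
\item A version of the $I$-method \cite{CKSTT} that covers the whole local range.
\end{itemize}

\subsection{Instability results}

\begin{theorem}\label{th:holder}
Let $0\le s<3/10$ and let $m,\theta,T,r,C>0$ be arbitrary. There are $u_0,u_0'\in H^\infty$, with $H^s$ norms at most $r$, and $t\in[0,T]$ such that the solutions of the unforced equation satisfy
\[
\|u(t)-u'(t)\|_{H^{-m}}>C\|u_0-u_0'\|_{H^m}^\theta .
\]
\end{theorem}

\begin{theorem}\label{th:nonuniq}
Let $0\le s<3/10$. There are $T>0$ and $F\in L^1([0,T];H^s)$ such that \eqref{ZK} has two distinct solutions in $C([0,T];H^s)$ with $u_0=0$.
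\end{theorem}

\begin{remark}
These theorems rule out any $L^2$ theory that gives a H\"older bound between two Sobolev norms, or that tolerates forces in $L^1L^2$. We do not decide the endpoint $s=3/10$. Nor do we decide whether the \emph{unforced} flow has a merely continuous extension to $H^s$ for $0\le s<3/10$. The probabilistic theorem of \cite{CL} is not addressed.
\end{remark}

\subsubsection*{Outline of the proof}

We choose the potential in the triad so that its Schr\"odinger operator has a double eigenvalue. A small change of the potential then rotates the trapped wave inside the eigenspace, and this rotation feeds back into the potential. The result is exponential growth at the rate $k^{1/2-5s/3}$. We follow it with approximate solutions of high order, in the spirit of Grenier \cite{Gr}. The form of Theorem \ref{th:holder} follows M\'etivier \cite{Me}.

Theorem \ref{th:nonuniq} is analogous to Vishik's theorem for the Euler equation \cite{Vi}. We chain infinitely many instabilities to obtain a nonzero solution of a linearized equation with zero data. We then conclude by Golovkin's trick, see \cite{DM}.

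\subsection{Organization of the paper}

Section \ref{sec:wp} reduces Theorem \ref{th:main} to Proposition \ref{prop:tri} and then proves that proposition. Section \ref{sec:inst} deduces Theorems \ref{th:holder} and \ref{th:nonuniq} from Proposition \ref{prop:app}, which is proved last.

\subsection{Notation}

Frequencies are $p=(\xi,n)\in\R\times\Z$. For dyadic $N\ge1$, $u_N=P_Nu$ is the sharp projection to $N\le\langle p\rangle<2N$. We let $T_m(f_1,f_2,f_3)$ be the integral of $m\hat f_1(p_1)\hat f_2(p_2)\hat f_3(p_3)$ over $p_1+p_2+p_3=0$, normalized so that $T_1=\int f_1f_2f_3$.

Given $N_1,N_2,N_3$, put $N=\max N_i$ and $K=\min N_i$. Let $\mathcal S$ be the set of triples with sum zero and $N_i\le\langle p_i\rangle<2N_i$. On $\mathcal S$, let $\xi_{\min}$ and $\xi_{\max}$ be the extreme values of $|\xi_i|$, and set
\begin{gather*}
\Phi=\sum\phi(p_i),\qquad v_i=\p_\xi\phi(p_i)=3\xi_i^2+n_i^2,\qquad \Theta=\max|v_i-v_j|,\\
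\omega=(\Theta+N\xi_{\min})^{1/2},\qquad \kappa=\min(K,\xi_{\max}).
\end{gather*}
We write $A\lea B$ if $A\le C_\eps N^\eps B$ for every $\eps>0$.

With $U(t)=S(-t)u(t)$, define (see \cite{HHK})
\[
\|u\|_{V^2(I)}^2=\sup_{t\in I}\|U(t)\|_2^2+\sup_{t_0<t_1<\dots\text{ in }I}\ \sum_j\|U(t_{j+1})-U(t_j)\|_2^2 .
\]
For $u$ defined on an interval $J$, let $\|u\|_{[L]}$ be the supremum of $\|u\|_{V^2(I)}$ over $I\subset J$ with $|I|\le1/L$. This norm decreases with $L$, and comparable values of $L$ give comparable norms.

\section{Proof of Theorem \ref{th:main}}\label{sec:wp}

\subsection{Reduction to trilinear estimates}

Let $\cN_L(m)$ be the least constant such that
\[
\Big|\int_IT_m(u_1,u_2,u_3)\,dt\Big|\le\cN_L(m)\prod\|u_i\|_{V^2(I)}\qquad\text{whenever } |I|\le1/L,\quad u_i=P_{N_i}u_i .
\]
Bernstein's inequality gives
\begin{equation}\label{triv}
|T_m(u_1,u_2,u_3)|\les K\sup|m|\prod\|u_i\|_2 .
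\end{equation}
This handles bounded $N$ everywhere below, so we take $N$ large.

Let $\Seq=\{\Theta\le c_0N^2\}$, with $c_0$ small. Outside $\Seq$ we have $\omega\approx N$. On $\Seq$, the vectors $w_i=(\sqrt3\xi_i,n_i)$ satisfy $2w_i\cdot w_j=-|w_i|^2+O(\Theta)$ for $i\neq j$. As observed in \cite{CL}, it follows that
\begin{equation}\label{rot}
\text{the other two vectors are the rotations of $w_i$ by $\pm2\pi/3$, up to $O(\Theta/N)$.}
\end{equation}
In particular $K\approx\xi_{\max}\approx\kappa\approx N$ on $\Seq$.

\begin{proposition}\label{prop:tri}
Let $1\le L\les N^2$.
\begin{enumerate}
\item[(a)] If $|m|\le N$, then $\cN_L(m)\lea(K/L)^{1/2}+(K/L)^{3/4}$. The second term can be dropped if $m=0$ on $\Seq$.
\item[(b)] If $|m|\le\omega(1+L/\kappa)^{-1/4}$, then $\cN_L(m)\lea L^{-1/2}$.
\item[(c)] Let $N_3=K\ll N$ and $|m|\le K$. If $|\xi_3|\gtrsim K$ and $|\Phi|\gtrsim N^2K$ on the support of $m$, then $\cN_L(m)\lea L^{-1/2}N^{-1}(K+L)^{1/2}$.
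\item[(d)] For $I,u_1,u_2$ as above and $N=\max(N_1,N_2)$,
\[
\||D_x|^{1/4}(u_1u_2)\|_{L^2(I;L^2)}\lea\min(N_1,N_2)^{1/2}L^{-1/4}\|u_1\|_{V^2(I)}\|u_2\|_{V^2(I)}.
\]
\end{enumerate}
\end{proposition}

Part (b) is the main estimate. We assume the proposition until Subsection \ref{sub:measure}. We fix $\delta=10^{-2}\min(s-\frac3{10},1-s)$, and $J$ denotes an interval of length at most $1$.

\subsection{Short-time bounds}

Given a dyadic $N_0\ge1$, put $Q=N_0^{1-s}$ and
\[
e_N=\max\{\min(1,Q/N),N^{-s}\},\quad \ell_N=\max\{Ne_N^{4/3},N^{3/5}\},\quad \bar\ell_N=\max\{\min(N,Q),N^{3/5}\}.
\]
Set $L_N=N^\delta\ell_N$ and $\bar L_N=N^\delta\bar\ell_N$. The sequences $e_N$ and $\bar\ell_N/N$ are nonincreasing, while $Ne_N$ and $\bar\ell_N$ are nondecreasing. Since $\max(Q^{4/3}N^{-1/3},N^{3/5})\ge Q^{6/7}$, we have $\bar\ell_N^{3/4}\le\ell_N\le\bar\ell_N$. For $N\gtrsim N_0$,
\begin{equation}\label{high}
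e_N\approx N^{-s},\qquad \ell_N\approx N^{3/5},\qquad\bar\ell_N\les N^{7/10}.
\end{equation}
Let $\Gamma$ denote both the cone $|\xi|\le\frac34|n|$ and the Fourier projection onto it.

\begin{lemma}\label{lem:short}
Let $u$ solve \eqref{ZK} on $J$, with $\|P_{\ge N}u\|_{L^\infty L^2}+\|P_NF\|_{L^1L^2}\le Ae_N$ for all $N$. Then
\[
\|u_N\|_{[L_N]}+\|\Gamma u_N\|_{[N^\delta\bar\ell_N^{3/4}]}\le C_{A,\eps}N_0^\eps e_N\qquad\text{for every }\eps>0 .
\]
\end{lemma}

\begin{proof}
We dualize the $\ell^2$ sum in the $V^2$ norm. This tests the nonlinearity against functions $\sum_j1_{[t_j,t_{j+1})}S(t)g_j$ with $\sum\|g_j\|_2^2\le1$, whose $V^2$ norms are $O(1)$. Cutting into intervals of length $1/L'\le1/L$, we get
\begin{equation}\label{dual}
\|u_{N_3}\|_{[L]}\les e_{N_3}+\sum_{N_1,N_2}\frac{L'}L\,\cN_{L'}(\xi_3)\|u_{N_1}\|_{[L']}\|u_{N_2}\|_{[L']}.
\end{equation}
Here $L'$ may depend on the term, and may be chosen separately on and off $\Seq$.

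Note that $|\xi_3|(1+L'/\kappa)^{1/4}\les N_3L'^{1/4}$, because $\kappa<1$ implies $|\xi_3|\le\kappa$. Hence (a) and (b) give
\begin{equation}\label{off}
\cN_{L'}(\xi_31_{\mathcal S\setminus\Seq})\lea\frac{N_3}N\min\{(N_3/L')^{1/2},L'^{-1/4}\}.
\end{equation}

Put $L_N^{(\theta)}=\max(L_N,N^\theta)$ and $\bar L_N^{(\theta)}=\max(\bar L_N,N^\theta)$. We prove the first bound with $L_N^{(\theta)}$ in place of $L_N$, lowering $\theta$ in finitely many steps until $\theta\le3/5$. For $\theta=2$ it follows from
\[
\|P_N\p_x(u^2)\|_2\les N^2\|u\|_2\|P_{\gtrsim N}u\|_2 .
\]
Suppose it holds for some $\theta\in[3/5,2]$, and use \eqref{dual} with $L=L_{N_3}^{(\theta-\delta/4)}$.

On $\Seq$ take $L'=L_{N_3}^{(\theta)}$, so that $N^{1+\delta}e_N^{4/3}\les L'\le N^{\delta/4}L$. By (a), the contribution is $\lea N_0^\eps N_3^{-\delta/4}e_{N_3}$.

Off $\Seq$ take $L'=\bar L_N^{(\theta)}$. If $\theta\ge5/4$, the first bound in \eqref{off} gives $\frac{L'}L\cN_{L'}\lea N_3^{(1+\theta)/2}/L$. If $\theta<5/4$, the second gives $\frac{L'}L\cN_{L'}\lea(\bar L_{N_3}^{(\theta)})^{3/4}/L$. Both quantities are at most $N_3^{-\delta/4}$. Since $\max(N_1,N_2)\approx N\ge N_3$, we also have $\sum N^\eps e_{N_1}e_{N_2}\les(N_0N_3)^{3\eps}e_{N_3}$. This completes the step.

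For the second bound, consider a triple in $\Seq$ with $p_3\in\Gamma$. If $|\xi_1|\ll N$ or $|\xi_2|\ll N$, then \eqref{rot} makes $|\xi_3|/|n_3|$ close to $1$, which is excluded. Thus $|\xi_3|\les\xi_{\min}\les\omega$. By (b), the second bound in \eqref{off} therefore holds for $\xi_31_\Gamma(p_3)$ on all of $\mathcal S$. Now apply \eqref{dual} to $\Gamma u_{N_3}$, with $L=N_3^\delta\bar\ell_{N_3}^{3/4}$ and $L'=\bar L_N$, and sum as before.
\end{proof}

\subsection{Differences of solutions}

We prove Theorem \ref{th:main}(ii). We may assume $s\le1/2$. Take $N_0=1$, so that $e_N=N^{-s}$ and $L_N=N^{3/5+\delta}$. The functions $w=u-u'$ and $z=(u+u')/2$ satisfy
\begin{equation}\label{lin}
w_t+\p_x\Delta w=\p_x(zw),
\end{equation}
and Lemma \ref{lem:short} gives $\|w_N\|_{[L_N]}+\|z_N\|_{[L_N]}\les N^{-s}$. Define
\[
r(p)=\max(|\xi|,\langle p\rangle^{-1/5}),\qquad W=r(D)^{-1/2}w,\qquad X=\sup_N\|W_N\|_{[L_N]}<\infty .
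\]
Then $\|w\|_{H^{-1/2}}\le\|W\|_2\le\|w\|_{H^{1/10}}$. We claim that on $J=[0,|J|]$, for some $c>0$,
\begin{equation}\label{boot}
X\les\|W\|_{L^\infty L^2}+|J|^cX,\qquad\|W\|_{L^\infty L^2}^2\le\|W(0)\|_2^2+C|J|^cX^2 .
\end{equation}
For small $|J|$ this gives $\|W\|_{L^\infty L^2}\le2\|W(0)\|_2$, and iteration yields \eqref{Lip}. Below, the indices $1,2$ refer to $W$ and the index $3$ to $z$.

For the first inequality we argue as in \eqref{dual}, with output frequency $N_2$. The multiplier is $|\xi_2|(r_1/r_2)^{1/2}\les(N_1N_2)^{1/2}$. By (a), a dyadic block contributes
\[
\lea\frac{L_N}{L_{N_2}}\frac{(N_1N_2)^{1/2}}N\Big(\frac KN\Big)^{1/2}\Big(\frac N{L_N}\Big)^{3/4}N_3^{-s}X\les N^{3/10-s}X .
\]
The last step is checked separately for $N_2\approx N$ and for $N_2=K\ll N$. By \eqref{triv} the block is also $\les|J|N^2X$. Summing the smaller of the two bounds gives $|J|^cX$.

For the second inequality we use
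\[
\|W(t)\|_2^2-\|W(0)\|_2^2=-i\int_0^tT_m(W,W,z),\qquad m=\Big(\frac{\xi_1}{r_1}+\frac{\xi_2}{r_2}\Big)(r_1r_2)^{1/2},
\]
where the right side is a sum of dyadic blocks. To justify this, differentiate $\|P_{\le R}W\|_2^2$. The result is $T_{m'}(w,w,z)$ with $|m'|\le2$. By (a), its time-integrated blocks are $\lea N^{-2s}$ uniformly in $R$, so we may let $R\to\infty$.

We show that
\begin{equation}\label{diffm}
\cN_{L_N}(m)\lea(N_3/N)^{1/2}L_N^{-1/2}.
\end{equation}
Where $r_1=|\xi_1|$ and $r_2=|\xi_2|$, the multiplier vanishes unless $\xi_1\xi_2>0$. In that case $\xi_{\max}=|\xi_3|$, so $|m|^2\les N_3\xi_{\min}$. On $\Seq$ this is at most $\omega^2$, and $\kappa\gtrsim L_N$. Off $\Seq$ we use $\xi_{\min}(1+L_N/\kappa)^{1/2}\les\kappa+(\kappa L_N)^{1/2}\les N$. In both cases (b) gives \eqref{diffm}.

Where, say, $r_1>|\xi_1|$, we have $|m|\les N_1^{-1/10}N_3^{1/2}$. Then (a) gives $(N_3/N)L_N^{-1/2}$ off $\Seq$, and $N^{3/20}L_N^{-3/4}\le L_N^{-1/2}$ on $\Seq$. This proves \eqref{diffm}.

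After summing over $O(L_N)$ time intervals, each block is $\lea L_N^{1/2}N^{-s}X^2\le N^{-\delta}X^2$. It is also $\les|J|N^2X^2$, and \eqref{boot} follows.

\subsection{Global bounds}

For dyadic $R$, let $q_R(p)=\min(|p|^2/R^2,1)$ and $c_R(t)^2=\langle q_R(D)u(t),u(t)\rangle$.

\begin{lemma}\label{lem:flux}
Let $u\in C(J;H^1)$ solve the unforced equation. Suppose that $\|u\|_2\le A$, and that $c_R\le AR^{-s}$ on $J$ for all $R\ge N_0$. Then
\[
|c_R(t)^2-c_R(t')^2|\le C_AR^{-2s-\delta}\qquad\text{for }t,t'\in J,\quad R\ge N_0,
\]
with $C_A$ independent of $N_0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:short} applies. Its factor $N_0^\eps\le R^\eps$ is absorbed by the gains below. Let $f_<$ be the projection of $f$ to $|p|\le R$, and let $f_>=f-f_<$. Since $\sum\xi_iq_R(p_i)=\Phi/R^2$ when all $|p_i|\le R$, we have
\begin{equation}\label{Ienergy}
\frac d{dt}\Big(\frac{c_R^2}2+\frac1{6R^2}\int u_<^3\Big)=-\frac i6T_m(u,u,u)+\frac1{4R^2}\int(u_<^2)_<\,\p_x(2u_<u_>+u_>^2),
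\end{equation}
where $m=1_{\max|p_i|>R}\sum\xi_iq_R(p_i)$. The correction on the left is $\les R^{-2}\|u\|_2^2\|u_<\|_{H^1}\les R^{-1-s}$, which is acceptable.

\emph{The cubic term.} Here $N\gtrsim R$. Write
\[
\sum\xi_iq_R(p_i)=\xi_1\big(q_R(p_1)-q_R(p_2)\big)+\xi_3\big(q_R(p_3)-q_R(p_2)\big).
\]
Labeling so that $N_3=K$, we get $|m|\les\kappa$. On $\Seq$, label instead so that $|\xi_3|=\xi_{\min}$. Then $|p_1|^2-|p_2|^2=O(\omega^2)$, so $|m|\les\omega^2/N\les\omega$. As $\kappa(1+L/\kappa)^{1/4}$ increases with $\kappa$, part (b) gives
\[
\cN_L(m)\lea L^{-1/2}(K/N)(1+L/K)^{1/4}.
\]

Let $N_3=K$ and $L=N^{3/5+\delta}$. By Lemma \ref{lem:short} and \eqref{high}, the two high factors are controlled in $\|\cdot\|_{[L]}$. So is $\Gamma u_K$, and so is all of $u_K$ if $K\approx N$ or $K=1$. The time integral of these blocks is
\[
\lea L^{1/2}\frac KN\Big(1+\frac LK\Big)^{1/4}e_KN^{-2s}\les L^{1/2}\Big(N^{-s}+\frac LN\Big)N^{-2s}\les N^{-2s-2\delta}.
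\]
We used $Ke_K\le Ne_N$ for $K\ge L$, and $e_K\le1$ for $K<L$.

There remains $(1-\Gamma)u_K$ with $1<K\ll N$. With $\bar p=p_1+p_3/2$,
\begin{equation}\label{quad}
\Phi=\tfrac34\phi(p_3)-p_3\cdot\nabla\phi(\bar p).
\end{equation}
Outside $\Gamma$ we have $|p_3\cdot\nabla\phi(\bar p)|\ge(|\xi_3|-|n_3|/\sqrt3)|\bar p|^2\gtrsim KN^2$. So (c) applies with $L=\bar L_N$, and these blocks are $\lea(\bar L_N/N)^{1/2}N^{-2s}\les N^{-2s-2\delta}$.

\emph{The quartic term.} Its time integral is
\[
\les R^{-3/2}\||D_x|^{1/4}(u_<^2)\|_{L^2L^2}\,\||D_x|^{1/4}(2u_<u_>+u_>^2)_<\|_{L^2L^2}.
\]
By (d), a product of frequencies $K\le N$ contributes $\lea K^{1/2}\bar L_N^{1/4}e_Ke_N$ to these norms. If $N\les R$, then $K^{1/2}e_K\le(Ke_K)^{1/2}\les R^{(1-s)/2}$ and $\bar L_N^{1/4}\les R^{0.18}$. Such products contribute $O(R^{7/10-s/2})$ to the first norm. They contribute $O(R^{7/10-3s/2})$ to the second, where $N\gtrsim R$.

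The second norm also contains products with $K\approx N\gg R$. By (d) and Bernstein's inequality, each is
\[
\les\min(N^{7/10},R^{5/4})N^{-2s}\le R^{5/24}N^{7/12-2s}.
\]
Their sum is $\les R^{4/5-2s}\le R^{7/10-3s/2}$. The quartic term is therefore $O(R^{-2s-1/10})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Data in $H^1$ have global solutions in $C(\R;H^1)$ that conserve mass \cite[Theorem 1.3]{MP}. Suppose in addition that $\|u_0\|_{H^s}\le A/2$, so that $c_R(0)\le AR^{-s}/2$. Given $T\ge1$, take the least $N_0$ with $2TC_AN_0^{-\delta}\le A^2/4$. The function $\sup_{R\ge N_0}R^sc_R(t)$ is continuous. A continuity argument and Lemma \ref{lem:flux} give
\begin{equation}\label{tail}
R^{2s}c_R(t)^2\le R^{2s}c_R(0)^2+2TC_AR^{-\delta},\qquad|t|\le T,\quad R\ge N_0 .
\end{equation}
Since $\|u\|_2^2+\sum_RR^{2s}c_R^2\approx\|u\|_{H^s}^2$, we obtain $\|u(t)\|_{H^s}\les_AN_0^s$, which is polynomial in $T$.

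Now let a sequence of $H^1$ data converge in $H^s$. The solutions are Cauchy in $C([-T,T];H^{-1/2})$ by \eqref{Lip}, and their $H^s$ tails are uniformly small by \eqref{tail}. Hence they converge in $C([-T,T];H^s)$ to a solution, which inherits \eqref{tail} and the conservation of mass. The same argument for a convergent sequence of $H^s$ data proves continuity.
\end{proof}

\subsection{Reduction of Proposition \ref{prop:tri} to measure estimates}\label{sub:measure}

For $\cA\subset\mathcal S$ and $\lambda\in\R$, let $\cA_\lambda=\cA\cap\{|\Phi-\lambda|\le L\}$. Define
\[
\mathsf C(\cA)=\sup_\lambda\ \sup_{\|g_i\|_2\le1}\int_{\cA_\lambda}|g_1(p_1)g_2(p_2)g_3(p_3)| .
\]
Let $\mathsf B_j(\cA)$ be the supremum, over $\lambda$ and $p_j$, of the measure in $\R\times\Z$ of the fibre of $\cA_\lambda$ over $p_j$. The quantity $\mathsf C$ is subadditive, and $\mathsf C^2\le\mathsf B_j$ by Cauchy--Schwarz.

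\begin{lemma}\label{lem:transfer}
If $|m|\le1_\cA$, then $\cN_L(m)\lea L^{-1}\mathsf C(\cA)+N^{-9}$. If moreover $|\Phi|\gtrsim\Lambda$ on $\cA$, then
\[
\cN_L(m)\lea(L\Lambda)^{-1/2}\max_j\mathsf B_j(\cA)^{1/2}+N^{-9}.
\]
\end{lemma}

\begin{proof}
Normalize $\|u_i\|_{V^2(I)}=1$ and let $U_i=1_IS(-t)u_i$. Splitting $\R$ into progressions of step $h$ shows that $\int\|U_i(t+h)-U_i(t)\|_2^2\,dt\les|h|$. Averaging over $|h|\le 1/M$, we find that the space-time Fourier transform $\tilde U_i$ has $L^2$ norm $\les M^{-1/2}$ on $|\tau|\ge M$. Its full norm is $\les L^{-1/2}$. By \eqref{triv}, we may smoothly truncate each $U_i$ to $|\tau|\les N^{20}$, at a cost $O(N^{-9})$.

Let $g_{i,k}(p)$ be the norm of $\tilde U_i(\cdot,p)$ in $L^2([kL,(k+1)L])$. Cauchy--Schwarz on dyadic ranges of $k$ gives $\sum_k\|g_{i,k}\|_2\lea L^{-1/2}$. By Young's inequality in $\tau$, the form is bounded by
\[
CL^{1/2}\sum_{k_1,k_2,k_3}\int_{|\Phi+(k_1+k_2+k_3)L|\le3L}|m|\,g_{1,k_1}g_{2,k_2}g_{3,k_3}.
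\]
This proves the first claim, and the second one when $\Lambda\les L$.

If $\Lambda\gg L$, some $|k_j|\gtrsim\Lambda/L$, say for $j=3$. Fix $k_1,k_2$. Each triple of frequencies allows $O(1)$ values of $k_3$. Cauchy--Schwarz in $(k_3,p_3)$ then bounds the sum over $k_3$ by $C\Lambda^{-1/2}\mathsf B_3^{1/2}\|g_{1,k_1}\|_2\|g_{2,k_2}\|_2$. Summing over $k_1,k_2$ finishes the proof.
\end{proof}

On the fibre over $p_k$ we have $\p_{\xi_i}\Phi=v_i-v_j$ and $\p_{\xi_i}^2\Phi=-6\xi_k$, where $\{i,j,k\}=\{1,2,3\}$. So each horizontal section of a fibre of $\cA_\lambda$ has length
\begin{equation}\label{sec}
\les\min\Big\{\frac L{\inf_\cA|v_i-v_j|},\ \Big(\frac L{|\xi_k|}\Big)^{1/2}\Big\}.
\end{equation}
These are the bounds behind the bilinear estimates of \cite{MP,CL}.

\begin{proof}[Proof of (a) and (d)]
Off $\Seq$, some pair has $|v_i-v_j|\gtrsim N^2$, and we can choose it to contain a frequency of size $O(K)$. The corresponding fibres meet $O(K)$ horizontal lines, so
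\begin{equation}\label{basic}
\mathsf C(\mathcal S\setminus\Seq)^2\les KL/N^2 .
\end{equation}
On $\Seq$, consider the pieces $\Theta\le\Theta_0=(LN)^{1/2}$ and $\Theta\approx\Theta_0>(LN)^{1/2}$. By \eqref{rot}, their fibres meet $O(1+\Theta_0/N)$ lines. For the first piece use \eqref{sec} with $|\xi_k|\approx N$. For the others use it with $|v_i-v_j|=\Theta$. Each piece has $\mathsf C^2\les L/N+(L/N)^{1/2}$, and (a) follows from Lemma \ref{lem:transfer}.

For (d), test against $u_3$ of norm one in $L^2L^2$. Repeat the last step of Lemma \ref{lem:transfer}, now with $\sum_k\|g_{3,k}\|_2^2\les1$. By \eqref{sec}, $|\xi_3|^{1/2}$ times the measure of the fibre over $p_3$ is $\les\min(N_1,N_2)L^{1/2}$. This gives (d).
\end{proof}

The sets below are defined by boundedly many polynomial inequalities of bounded degree, so they also make sense for real $n$.

\begin{lemma}\label{lem:count}
Let $E\subset\R^2$ be a bounded semialgebraic set of bounded complexity, and let $l(n)$ be the length of its section at height $n$. Then $\sum_{n\in\Z}l(n)\le\operatorname{area}(E)+C\sup l$.
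\end{lemma}

\begin{proof}
Each section consists of boundedly many intervals. By the Tarski--Seidenberg theorem their endpoints, and hence $l$, are semialgebraic of bounded complexity. So $\{l>t\}$ has $O(1)$ components and contains at most $|\{l>t\}|+C$ integers. Integrate over $0<t<\sup l$.
\end{proof}

\begin{proof}[Proof of (c)]
As in \eqref{basic}, $\mathsf B_1,\mathsf B_2\les KL/N^2\le L/K$. For fixed $p_3$, write \eqref{quad} in polar coordinates for $\bar p$ as $\Phi=\frac34\phi(p_3)-\varrho^2f(\vartheta)$. On the set in question $|f|\gtrsim K$, so the fibre has area $O(L/K)$. Lemma \ref{lem:count} and \eqref{sec} give $\mathsf B_3\les1+L/K$. Now use Lemma \ref{lem:transfer} with $\Lambda=N^2K$.
\end{proof}

\subsection{Analysis of the resonant set}

As in \cite{GH}, put $\alpha=\xi+n/\sqrt3$ and $\beta=\xi-n/\sqrt3$. Then $\phi=\frac12(\alpha^3+\beta^3)$ and $v=\frac32(\alpha^2+\beta^2)$. Write $\vec\alpha=(\alpha_1,\alpha_2,\alpha_3)$, and likewise for the other variables. These vectors lie in the plane $\Pi\subset\R^3$ of vectors with sum zero. Set $\sigma=\min(|\vec\alpha|,|\vec\beta|,|\vec\xi|)$.

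\begin{lemma}\label{lem:LW}
Fix $c_1,C_1>0$. Let $\cA\subset\mathcal S$ be the set where $\Theta\approx\Theta_0$, $\sigma\approx\sigma_0$, $N\xi_{\min}\le C_1\Theta$ and $\sigma\ge c_1\kappa$. Then
\[
\mathsf C(\cA)^2\lea L/\Theta_0+L^{3/2}N^{-2}\sigma_0^{-1/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: rescaling.} Let $\epsilon=\sigma_0/N$ and fix a small $c$. By the symmetry $n\to-n$, it suffices to treat two regions. Region I is given by $|\vec\xi|\ge cN$ and $|\vec\alpha|\ge|\vec\beta|$. Region II is given by $|\vec\xi|<cN$. In each we define $a,b\in\Pi$, with $|a|\approx|b|\approx1$, and $Y,\Psi,G$ by the following table. We write $z_i=(a_i,b_i)$ and $a\wedge b=a_1b_2-a_2b_1$, and set $D=\det(G(z_2)-G(z_1),G(z_3)-G(z_1))$.
\[
\begin{array}{c|c|c}
&\text{I}&\text{II}\\\hline
\text{variables}&\vec\alpha=Na,\ \ \vec\beta=\sigma_0b&\vec\xi=\sigma_0a,\ \ \vec n=Nb\\
Y&N^2/\sigma_0&N\\
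\Psi&\frac12\sum(a_i^3+\epsilon^3b_i^3)&\sum(a_ib_i^2+\epsilon^2a_i^3)\\
G(z_i)&(a_i^2,\ b_i^2)&(b_i^2+3\epsilon^2a_i^2,\ a_ib_i)\\
D&-(a\wedge b)(a\cdot b)&\frac12(a\wedge b)(|b|^2-3\epsilon^2|a|^2)
\end{array}
\]
In both regions $\Phi=N\sigma_0Y\Psi$ and $dp_i\approx N\sigma_0\,dz_i$. The vector $\nabla\phi(p_i)$ is the image of $G(z_i)$ under a linear map with determinant of size $N^4\sigma_0/Y$. Also, $v_i/N^2$ is a linear function of $G(z_i)$, with coefficients continuous in $\epsilon$.

Put $\eta_0=YL^{1/2}N^{-2}\sigma_0^{-1/2}\gtrsim N^{-3/2}$. Our goal is
\begin{equation}\label{goal}
\mathsf C^2\lea L/\Theta_0+L\eta_0/Y .
\end{equation}
On $\Seq$ we have $\sigma\approx N$, which forces $\eta_0\ll1$. So if $\eta_0\ge1$, then \eqref{basic} applies. It gives \eqref{goal}, because $K\approx\kappa\les\sigma_0$ in region I and $K\le N$ in region II. Assume from now on that $\eta_0<1$. On $\cA_\lambda$, the function $\Psi$ varies by at most $2L/(N\sigma_0Y)\les\eta_0^2$.

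The points $(a,b,\epsilon)$ lie in a fixed compact set, on which $\epsilon=0$ is allowed. We include in its definition the closed condition $\xi_{\min}/N\le C_1\Theta/N^2$. In region I we also include $|a+\epsilon b|\ge2c$. In region II we include $\epsilon|a|\le c$, so that the last factor of $D$ is $\approx1$. By compactness, it suffices to prove \eqref{goal} in a small ball around each point of this set.

\emph{Step 2: zeros of $D$.} Call an index $i$ \emph{good} at a zero of $D$ if $(\Psi,D)$, restricted to the fibre where $z_i$ is constant, has invertible differential there. Let $a^*=(a_2-a_3,a_3-a_1,a_1-a_2)$, and define $b^*$ likewise. Then $a^*\perp a$ and $|a^*|=\sqrt3|a|$. On the fibre over $z_1$,
\[
d(a\wedge b)=a_1\,db_2-b_1\,da_2,\qquad d(a\cdot b)=b_1^*\,da_2+a_1^*\,db_2 .
\]
In region I, moreover, $d\Psi=-\frac32(a_1a_1^*\,da_2+\epsilon^3b_1b_1^*\,db_2)$. Exactly one factor of $D$ vanishes, so there are two cases.

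Suppose $b=ta$. Up to a nonzero factor, the Jacobian for the index $i$ is $(1+\epsilon^3t^3)a_i^2a_i^*$ in region I and $(t^2+\epsilon^2)a_i^2a_i^*$ in region II. The prefactors are nonzero, in region I because $a+\epsilon b\ne0$. At most one $a_i$ and at most one $a_i^*$ vanish, so some index is good.

Suppose $a\perp b$, in region I, and let $\hat a,\hat b$ be the corresponding unit vectors. Up to a nonzero factor, the Jacobian is
\[
a_i(a_i^*)^2-\epsilon^3b_i(b_i^*)^2=3\hat a_i\hat b_i\big(|a|^3\hat b_i-\epsilon^3|b|^3\hat a_i\big).
\]
The three vectors $(\hat a_i,\hat b_i)$ span lines at mutual angles $\pi/3$. At most one of them is a coordinate axis, and at most one annihilates the last factor. Again some index is good.

We also need the good index $i$ to satisfy
\begin{equation}\label{vel}
|v_j-v_k|\gtrsim\Theta_0,\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}
At the base point the three points $G(z_l)$ are collinear. Also $G(z_j)\ne G(z_k)$, since $d\Psi\ne0$ on the fibre. If $\Theta/N^2\ne0$ at the base point, then $v$ is not constant on that line, and \eqref{vel} holds nearby.

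If $\Theta/N^2=0$ at the base point, we are in region I and the triangle $(\alpha_i,\beta_i)$ is equilateral. Thus $a\perp b$ and $|a|=\epsilon|b|$, and the bad lines have angles $0,\pi/4,\pi/2$. The closed condition gives $\xi_{\min}=0$, so the lines through the vertices have angles $3\pi/4,\pi/12,5\pi/12$. Hence all indices are good. We obtain \eqref{vel} by splitting the ball according to the pair that attains $\Theta$.

\emph{Step 3: the estimate.} Near a zero of $D$, label the good index $1$. If the ball is small, $(\Psi,D)$ is uniformly bi-Lipschitz on each fibre over $z_1$. The part of such a fibre of $\cA_\lambda$ where $|D|\le\eta_0$ has area $O(L\eta_0/Y)$ in the original variables. By \eqref{sec}, \eqref{vel} and Lemma \ref{lem:count}, this part satisfies \eqref{goal}.

Split the rest into $O(\log N)$ pieces. On each, $|D|\approx\eta\ge\eta_0$ and $D$ varies by at most $c'\eta$, with $c'$ small. Shrinking the ball, we may assume $\eta\ll c'$. Two points $z,z'$ of such a piece that lie in $\cA_\lambda$ and have $z_1=z_1'$ satisfy $|z-z'|\les c'\eta+\eta_0^2\les c'\eta$. Therefore
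\begin{equation}\label{pol}
|\det(G(z_2')-G(z_1),G(z_3)-G(z_1))|\gtrsim\eta .
\end{equation}
Around a point where $D\ne0$, \eqref{pol} holds with $\eta=1$ on a whole small ball, which we treat as one piece. Splitting once more, we may assume that one of $|v_1-v_2|$ and $|v_1-v_3|$ is $\gtrsim\Theta_0$ throughout the piece. Call the piece $\cA'$.

Apply Cauchy--Schwarz on each fibre over $p_1$, and then in $p_1$. This gives
\[
\Big(\int_{\cA'_\lambda}|g_1g_2g_3|\Big)^2\le\|g_1\|_2^2\iint|g_2(p_2)|^2|g_3(p_3')|^2\,|E(p_2,p_3')|\,dp_2\,dp_3' .
\]
Here $E(p_2,p_3')$ is the set of $p_1$ for which both
\[
(p_1,p_2,p_3)=(p_1,p_2,-p_1-p_2)\quad\text{and}\quad(p_1,p_2',p_3')=(p_1,-p_1-p_3',p_3')
\]
belong to $\cA'_\lambda$. The two values of $\Phi$ are quadratic polynomials in $p_1$. Their gradients are $\nabla\phi(p_1)-\nabla\phi(p_3)$ and $\nabla\phi(p_1)-\nabla\phi(p_2')$. By \eqref{pol}, their Jacobian has size $\gtrsim\eta N^4\sigma_0/Y$ on $E$. By B\'ezout's theorem, each value has at most four nondegenerate preimages. Hence
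\[
\operatorname{area}(E)\les\frac{L^2Y}{\eta N^4\sigma_0}=\frac{L\eta_0^2}{Y\eta}\le\frac{L\eta_0}Y .
\]
One of the two polynomials has $\xi_1$-derivative of size $\gtrsim\Theta_0$ on $E$, so the sections of $E$ have length $O(L/\Theta_0)$. Lemma \ref{lem:count} now gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of (b)]
If $K\les1$ or $L\ge K^3$, then $\Seq$ is empty and (a) suffices. Part (a) also handles the set $\kappa\le N^{-2}$, where $|m|\les N^{1/2}$. We exclude these situations and consider four cases, each outside the previous ones. The constant $C_1$ is large and $c_1$ is small.

\emph{Case 1: $\omega^2\le(LN)^{1/2}$.} Here $|m|\le(LN)^{1/4}(1+L/N)^{-1/4}$, and (a) gives the claim.

\emph{Case 2: $C_1\Theta\le N\xi_{\min}$.} This set lies in $\Seq$. Localize to $\xi_{\min}\approx\nu$, where $(L/N)^{1/2}\les\nu\les N$. The identity $\Phi=\sum\xi_i(v_i-v_1)-6\xi_1\xi_2\xi_3$ gives $|\Phi|\gtrsim N^2\nu$, as in \cite{CL}. By \eqref{rot} and \eqref{sec}, $\mathsf B_j\les(1+\nu)(L/\nu)^{1/2}\les(LN)^{1/2}$. Since $|m|^2\les N\nu(N/L)^{1/2}$, the second part of Lemma \ref{lem:transfer} gives the claim.

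\emph{Case 3: $\sigma\le c_1\kappa$.} Say $|\vec\beta|\le c_1K$. Then $|\alpha_i|\approx|\xi_i|\approx N_i$ and $|\Phi|\approx N^2K$. If $K\ll N$, part (c) gives $L^{-1/2}K^{-1/2}(1+L/K)^{1/4}\les L^{-1/2}$. If $K\approx N$, then $\mathsf B_j\les(LN)^{1/2}$ by \eqref{sec}, and we conclude as in Case 2 with $\nu=N$.

\emph{Case 4: the rest.} It is covered by $O(\log^2N)$ sets as in Lemma \ref{lem:LW}. On each of them,
\[
|m|^2\les\Theta_0(1+L/\sigma_0)^{-1/2},\qquad\mathsf C^2\lea(L/\Theta_0)(1+L/\sigma_0)^{1/2}.
\]
The first part of Lemma \ref{lem:transfer} gives the claim.
\end{proof}

This completes the proofs of Proposition \ref{prop:tri} and Theorem \ref{th:main}.

\section{Proof of Theorems \ref{th:holder} and \ref{th:nonuniq}}\label{sec:inst}

Let $\cR(u)=u_t+\p_x\Delta u-\frac12\p_x(u^2)$. Both theorems follow from the next statement.

\begin{proposition}\label{prop:app}
Let $0\le s<3/10$ and let $m\ge20$ be an integer. There are $c,C_0>0$ with the following property. For every $A$ and every sufficiently large integer $k$, there are $t_*\le k^{-c}$ and real $u_1,u_2\in C^\infty([0,t_*];H^\infty)$ such that, with $d=u_2-u_1$ and uniformly in time,
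\begin{gather*}
\|u_j\|_{H^s}+\|\p_x(d^2)\|_{H^s}\le k^{-c},\qquad\|u_j\|_{H^{m+1}}\le k^{C_0},\\
\|\cR(u_j)\|_{H^m}+\|d(0)\|_{H^m}\le k^{-A},\qquad\|d(t_*)\|_{H^{-m}}\ge k^{-C_0}.
\end{gather*}
\end{proposition}

Exponents denoted by $C$ in this section do not depend on $A$, on $k$, or on the parameter $B$ below.

\subsection{Proof of Theorem \ref{th:holder}}

We may assume that $m\ge20$ is an integer. Let $\mathsf S_t$ be the flow, and suppose that the reverse inequality always holds. Divide $[0,t_*]$ into at most $k^C$ intervals $[t_i,t_{i+1}]$ of length at most $k^{-C_0}$. The classical energy inequality for $w=\mathsf S_{t-t_i}u_j(t_i)-u_j(t)$ is
\[
\frac d{dt}\|w\|_{H^m}\les(k^{C_0}+\|w\|_{H^m})\|w\|_{H^m}+k^{-A}.
\]
Thus the exact solution stays in $H^\infty$ on $[t_i,t_{i+1}]$, and $\|w(t_{i+1})\|_{H^m}\les k^{-A}$. For large $k$, the assumed H\"older bound applies from time $t_{i+1}$ and gives
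\[
\|\mathsf S_{t_*-t_i}u_j(t_i)-\mathsf S_{t_*-t_{i+1}}u_j(t_{i+1})\|_{H^{-m}}\les k^{-\theta A}.
\]
Sum over $i$ for $j=1,2$, and apply the H\"older bound once more to $u_1(0),u_2(0)$. We obtain $k^{-C_0}\le\|d(t_*)\|_{H^{-m}}\les k^{C-\theta A}$. This is false for large $A$ and $k$.\qed

\subsection{Proof of Theorem \ref{th:nonuniq}}

We will construct a nonzero solution of \eqref{lin} with zero data. The first lemma keeps its frequencies under control.

\begin{lemma}\label{lem:reg}
Let $z,w\in C(J;H^\infty)$ satisfy \eqref{lin}, with $|J|\le1$. Suppose that $\|z\|_{L^\infty H^{10}}+\|z_t+\p_x\Delta z\|_{L^1H^{10}}\le M$, where $M\ge2$. Then, for $t_0\in J$,
\[
\|w\|_{L^\infty H^6}\le M^C\big(\|w(t_0)\|_{H^6}+\|w\|_{L^\infty L^\infty}\big).
\]
\end{lemma}

\begin{proof}
Duhamel's formula gives $\|w_N\|_{[N]}\les MN^{-6}\|w\|_{L^\infty H^6}$ and $\|z_N\|_{[1]}\les MN^{-10}$. The derivative of $\|w\|_{H^6}^2$ is a trilinear form in $(w,w,z)$ with multiplier of size
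\[
|\xi_1\langle p_1\rangle^{12}+\xi_2\langle p_2\rangle^{12}|\les N^{12}N_3 .
\]
By Proposition \ref{prop:tri}(a) with $L=N$, each time-integrated block is $\lea M^3N^{-1/2}\|w\|_{L^\infty H^6}^2$. The blocks with $N\ge CM^9$ can therefore be absorbed. By \eqref{triv}, the others total at most $M^C\|w\|^2_{L^\infty L^2}$. Finally, $\frac d{dt}\|w\|_2^2=\int z_xw^2$ gives $\|w\|_{L^\infty L^2}\le\|w(t_0)\|_2+M\|w\|_{L^\infty L^\infty}$.
\end{proof}

The second lemma amplifies any sufficiently regular datum by means of a small potential.

\begin{lemma}\label{lem:step}
There is $B$ such that the following holds for large $k$. Let $0\ne w_0\in H^\infty$ satisfy $\|w_0\|_{H^6}\le k^B\|w_0\|_\infty$. Then there are $t_1\in[k^{-2B},2k^{-c}]$ and $z\in C([0,t_1];H^\infty)$, vanishing at both endpoints, such that
\[
\|z\|_{L^\infty H^s}+\|\cR(z)\|_{L^1H^s}\les k^{-c},\qquad\|z\|_{W^{1,\infty}H^{10}}\le C(k),
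\]
and the solution of \eqref{lin} with datum $w_0$ satisfies
\[
\|w(t_1)\|_\infty\ge k\|w_0\|_\infty,\qquad\|w\|_{L^\infty H^6}\le(k/2)^B\|w(t_1)\|_\infty .
\]
\end{lemma}

\begin{proof}
Take $B$ much larger than the exponents $C$ below. Apply Proposition \ref{prop:app} with $m=20$ and $A=100B$, and let $z^0=(u_1+u_2)/2$. Then
\[
\cR(z^0)=\tfrac12\big(\cR(u_1)+\cR(u_2)\big)+\tfrac18\p_x(d^2)=O(k^{-c})\quad\text{in }H^s .
\]
Moreover, $d$ solves \eqref{lin} with potential $z^0$, up to an error $O(k^{-A})$.

\emph{An adjoint solution.} Solve $\varphi_t+\p_x\Delta\varphi=z^0\varphi_x$ with $\varphi(t_*)=d(t_*)$. Then $\psi=\varphi_x$ solves \eqref{lin} with potential $z^0$. Differentiating $\langle d,\varphi\rangle$ gives $k^{-2C_0}\les k^{-A}\|\varphi\|_{L^\infty L^2}$. Duhamel's formula gives $\|\varphi\|_{L^\infty L^2}\les1+\|\psi\|_{L^\infty L^\infty}$. Hence $\max|\psi|\ge k^{A-C}$.

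Divide $\varphi$ by this maximum, discard the times before it is attained, and translate in space and time. We then have
\[
|\psi(0,0)|=\|\psi\|_{L^\infty L^\infty}=1,\qquad\|\varphi(t_*)\|_{H^7}\le k^{C-A}.
\]
By Lemma \ref{lem:reg} and the equation, $\psi$ is $k^C$-Lipschitz in $(t,x,y)$. In particular $t_*\ge k^{-C}$.

\emph{Seeding the instability.} By translation and homogeneity, assume $|w_0(0)|=\|w_0\|_\infty=1$. Let $\rho=k^{-2B}$ and $\chi(t)=\min(t/\rho^{30},1)$. Fix a nonzero bump function $\mathsf b\ge0$ supported in $(0,1)^3$, and set
\[
z=\chi z^0\pm\rho^{20}\mathsf b\big((t,x,y)/\rho\big).
\]
Lemma \ref{lem:reg} applies to $z$ with $M=k^C$. The required bounds on $z$ hold because
\[
\cR(\chi z^0)=\chi\cR(z^0)+\chi'z^0+\tfrac12(\chi-\chi^2)\p_x\big((z^0)^2\big),
\]
while the bump contributes $O(\rho^{10}k^C)$.

For $t\le\rho$, Gronwall's inequality gives $\|w\|_{H^6}\les k^B$, so $w$ is $k^{B+C}$-Lipschitz there. On the support of the bump, $w\psi$ is therefore close to $w_0(0)\psi(0,0)\in\{1,-1\}$. Now
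\[
\langle w,\varphi\rangle(t_*)=\langle w_0,\varphi(0)\rangle+\iint(z^0-z)w\psi .
\]
The term $(1-\chi)z^0$ contributes $O(\rho^{29})$. The bump contributes a term of size $\approx\rho^{23}$, and we choose its sign to agree with that of $\langle w_0,\varphi(0)\rangle$. Thus $\|w(t_*)\|_2\gtrsim\rho^{23}k^{A-C}\ge k^{50B}$. By Lemma \ref{lem:reg}, $\|w(t)\|_\infty$ must reach $k^B$, at a first time $t^\sharp\le t_*$. The same lemma gives $\|w\|_{H^6}\le k^{B+C}$ on $[0,t^\sharp]$.

\emph{Switching off.} Let $t_1=t^\sharp+\rho$, and redefine $z(t)=\rho^{-1}(t_1-t)z(t^\sharp)$ on $[t^\sharp,t_1]$. This adds $O(k^{-c}+\rho k^C)$ to $\|\cR(z)\|_{L^1H^s}$. On that interval $\|w\|_{H^6}\les k^{B+C}$, and $w$ changes by at most $\rho k^{B+C}\le1$ in $L^\infty$. Both conclusions on $w$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonuniq}]
Let $k_n=2^n$ and fix a large $n_0$. Starting from a fixed nonzero function in $H^\infty$, apply Lemma \ref{lem:step} successively with $k_\nu,k_{\nu-1},\dots,k_{n_0}$, where $\nu$ is large. The conclusion of each step is the hypothesis of the next.

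Concatenate the steps and translate so that the final time is $0$. Translate in space and multiply $w$ by a constant so that $w(0,0)=\|w(0)\|_\infty=1$. On the interval of step $n$,
\begin{equation}\label{decay}
\|z\|_{H^s}\les k_n^{-c},\qquad\|w\|_{H^6}\le k_n^B\prod_{n_0\le j<n}k_j^{-1}.
\end{equation}
Both bounds are independent of $\nu$ and tend to zero as $n\to\infty$.

Let $\nu\to\infty$ along a subsequence for which the endpoints of every step converge. The limiting steps fill a bounded interval $(-T,0]$, with $T>0$. On its compact subintervals, $z$ and $w$ are uniformly Lipschitz in time, with values in $H^{10}$ and $H^3$ respectively. By Arzel\`a--Ascoli, a further subsequence converges locally uniformly in $(t,x,y)$.

The limit solves \eqref{lin} and has $w(0,0)=1$. By weak lower semicontinuity it retains the Lipschitz bounds and \eqref{decay}, and $\|\cR(z)\|_{L^1H^s}\les\sum k_n^{-c}$. Hence $z,w\in C([-T,0];H^s)$, and both vanish at $-T$. Finally,
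\[
\cR(z+w)=\cR(z-w)=\cR(z)-\tfrac12\p_x(w^2)\in L^1H^s .
\]
After a time shift, $z\pm w$ are the required solutions.
\end{proof}

\subsection{A double eigenvalue}

We turn to Proposition \ref{prop:app}. Primes now denote derivatives in $X\in\R$. For a complex function $a$, let $\mathsf V(a)=\left(\begin{smallmatrix}0&a\\\bar a&0\end{smallmatrix}\right)$. Let $\mathrm{Sym}$ be the space of real symmetric $2\times2$ matrices, with the trace inner product. Given functions $f_1,f_2$ and $\varrho\in\mathrm{Sym}$, define
\[
g_\varrho=\sum\varrho_{ij}f_if_j,\qquad\mathsf M(\alpha)_{ij}=\Re\int\alpha\,\overline{f_if_j},\qquad\Omega\varrho=\mathsf M(g_\varrho').
\]
Integration by parts shows that $\Omega$ is antisymmetric on $\mathrm{Sym}$.

\begin{lemma}\label{lem:spec}
There are $a_0\in C_c^\infty(\R;\mathbb C)$ and $E<0$ with the following properties. The $E$-eigenspace of $H=-3\p_X^2+\mathsf V(a_0)$ has a basis $\mathbf e_i=(f_i,\bar f_i)$, $i=1,2$, with $\Re\int f_i\bar f_j=\delta_{ij}$. The map $\mathsf M:H^\infty\to\mathrm{Sym}$ is onto. The kernel of $\Omega$ is spanned by a positive definite matrix $\varrho_*$.
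\end{lemma}

\begin{proof}
Choose $P_0\in C_c^\infty(\R;\mathbb C)$ with $\Im\int P_0'\bar P_0\ne0$. For small $\eta>0$, let $P=\eta P_0$ and $q=P'$. Let $g>0$ be the ground state of $-\p_X^2-|q|^2$, with eigenvalue $-\varkappa^2<0$ and $\max g=1$. Since $\varkappa^2\le\max|q|^2$, we have $g''=O(\eta^2)$. The maximum of $g$ is attained in the convex hull of the support of $q$, so $g=1+O(\eta^2)$ there.

Let $F_1,F_2$ solve $F'=q\bar F$ and equal $1$ and $i$, respectively, near $-\infty$. Direct differentiation shows that $f_i=gF_i$ satisfies
\[
f_i''=\varkappa^2f_i+(q'+2qg'/g)\bar f_i .
\]
Take $a_0=3(q'+2qg'/g)$ and $E=-3\varkappa^2$. The vectors $(f_i,\bar f_i)$ are independent, exponentially decaying eigenfunctions. They span the eigenspace, since the solutions that decay at $-\infty$ form a space of dimension two. The assertions on $\mathsf M$ and $\Omega$ are invariant under real changes of basis. We may therefore verify them now and orthonormalize afterwards.

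Let $R(X)=\int_{-\infty}^Xq\bar P$. Up to $O(\eta^3)$ in $C^1$, we have $F_1=1+P+R$ and $F_2=i(1-P+R)$. To the same accuracy,
\[
G_0:=\tfrac12(F_1^2+F_2^2)=2P,\quad G_1:=\tfrac12(F_1^2-F_2^2)=1+2R+P^2,\quad G_2:=F_1F_2=i(1+2R-P^2).
\]
These functions equal $0,1,i$ near $-\infty$, and $G_0\not\equiv0$. So they are independent over $\R$, and $\mathsf M$ is onto. The bilinear form of $\Omega$ has entries
\[
\Omega_{jl}=\Re\int g^2\bar G_j\,(g^2G_l)'=\tfrac12\Re\int g^4(\bar G_jG_l'-\bar G_j'G_l).
\]
The last integrand vanishes outside the support of $q$. Since $P$ has compact support, we find
\[
\Omega_{01},\ \Omega_{02}=O(\eta^3),\qquad\Omega_{12}=-2\eta^2\Im\int P_0'\bar P_0+O(\eta^3).
\]
Thus $\Omega\ne0$, and its kernel is spanned by $I+O(\eta)$.
\end{proof}

\begin{lemma}\label{lem:unst}
There are $\zeta^0\in\mathbb C^2$, $e\in\R$ and $\alpha^0\in H^\infty$ such that $(\alpha,\zeta)=(\tau\alpha^0,\zeta^0)$ solves
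\begin{equation}\label{red}
\alpha_\tau+a_0'''-g_{\Re\zeta\zeta^*}'=0,\qquad\zeta_\tau-i(\mathsf M(\alpha)-e\tau)\zeta=0 .
\end{equation}
The linearization at this solution has a solution $e^{\gamma\tau}(\alpha^1,\zeta^1)$, with $\gamma>0$ and $0\ne\alpha^1\in H^\infty$.
\end{lemma}

\begin{proof}
The range of $\Omega$ is $\varrho_*^\perp$, which does not contain $I$. So we can solve $\Omega\varrho=\mathsf M(a_0''')+eI$ for $e$ and $\varrho$. Adding a large multiple of $\varrho_*$ makes $\varrho$ positive definite. Take $\alpha^0=g_\varrho'-a_0'''$ and $\zeta^0=\varrho^{1/2}(1,\pm i)^T$. Then $\mathsf M(\alpha^0)=eI$, and $\zeta^0\zeta^{0*}=\varrho+i\mathsf J$ with $\mathsf J\ne0$ real and antisymmetric. This gives a solution of \eqref{red}.

The map $M\mapsto\Omega[\mathsf J,M]$ on $\mathrm{Sym}$ annihilates $I$. Identify $\mathrm{Sym}/\R I$ with the plane of traceless matrices. The induced map is the product of two antisymmetric maps of that plane: $[\mathsf J,\cdot]$ and the compression of $\Omega$. Both are nonzero, the second because the plane does not contain $\varrho_*$. Their product is thus a nonzero multiple of the identity. Changing the sign in $\zeta^0$ changes the sign of $\mathsf J$, so we can make this multiple equal to $\gamma^2>0$.

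Let $M\ne0$ satisfy $\Omega[\mathsf J,M]=\gamma^2M$. Put $\zeta^1=i\gamma^{-1}M\zeta^0$ and $\alpha^1=\gamma^{-2}g_{[\mathsf J,M]}'$. Then
\[
\mathsf M(\alpha^1)=M,\qquad\Re(\zeta^1\zeta^{0*}+\zeta^0\zeta^{1*})=\gamma^{-1}[\mathsf J,M].
\]
These two identities give the linearized equations.
\end{proof}

\subsection{Proof of Proposition \ref{prop:app}}

Since $s<3/10$, we can fix $\beta$ with $2s/3<\beta<1/5$. Put
\[
\lambda=k^\beta,\qquad\mu=k\lambda,\qquad h=\mu^{-1/2},\qquad\tau_*=A'\gamma^{-1}\log(1/h),
\]
where the integer $A'$ is large depending on $A$. We build approximate solutions with carrier frequency $\mu$ and rescale them at the end.

\emph{Step 1: the profile equations.} We look for a real finite sum $\sum U_{j,l}(\tau,X)e^{i(j\vartheta+l\mu y)}$, where
\[
\tau=t/h,\qquad X=x+4\mu^2t,\qquad\vartheta=\mu x+(2\mu^3+\mu E)t+e\tau^2/2 .
\]
The $(j,l)$ mode of the equation is
\begin{multline}\label{mode}
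\big[ij\mu^3(2-j^2-l^2)+\mu^2(4-3j^2-l^2)\p_X+ij\mu(3\p_X^2+E)+h^{-1}(\p_\tau+ije\tau)+\p_X^3\big]U_{j,l}\\
=\tfrac12(ij\mu+\p_X)(U^2)_{j,l}.
\end{multline}
The first two terms both vanish exactly for the six modes $(0,\pm2)$ and $(\pm1,\pm1)$. We set
\[
U_{0,2}=a_0+h\alpha,\qquad\psi:=(U_{1,1},U_{1,-1})=\sum\zeta_i\mathbf e_i+h\psi^\perp,
\]
with $\psi^\perp$ orthogonal to $\mathbf e_1,\mathbf e_2$. Outside the six modes we set $U_{j,l}=h^3\Sigma_{j,l}$. Throughout, $U_{-j,-l}=\overline{U_{j,l}}$. The unknown is $Z=(\alpha,\zeta,\psi^\perp,\Sigma)$.

Let $w(\tau)$ be either $h^p$ or $h^p\varpi$, where $p\geq0$ and $\varpi=e^{\gamma(\tau-\tau_*)}\le1$. We write $Z=\cO(w)$ if $Z$ has finitely many modes, in a set independent of $h$, and
\[
\|\p_\tau^iZ(\tau)\|_{H^n}\le C_n\tau_*^{C_n}w(\tau)\qquad\text{for all }i\le n\text{ and }\tau\in[-1,\tau_*].
\]
The letter $\mathcal G$ denotes expressions of degree at most two in $Z$, built from products and from linear operations that preserve these classes.

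Up to terms containing $h^3\Sigma$, we have $\frac12(U^2)_{0,2}=U_{1,1}\overline{U_{1,-1}}$, and the modes $(1,\pm1)$ of $\frac12U^2$ form the vector $\mathsf V(U_{0,2})\psi$. So the equation for $\psi$ is
\[
\psi_\tau+ie\tau\psi-ih^{-1}(H-E)\psi-i\mathsf V(\alpha)\psi=h\mathcal G .
\]
Its projection on the eigenspace, together with the mode $(0,2)$, is the system \eqref{red} with right sides $h\mathcal G$. Its orthogonal projection $\Pi^\perp$ reads
\begin{equation}\label{perp}
\psi^\perp+(H-E)^{-1}\Pi^\perp\mathsf V(\alpha)\sum\zeta_i\mathbf e_i=h\mathcal G .
\end{equation}
The operator $(H-E)^{-1}\Pi^\perp$ is bounded on each $H^n$, since $E$ is an isolated eigenvalue.

For the remaining modes with $j\ne0$, division by the first coefficient in \eqref{mode} gives $\Sigma_{j,l}=h\mathcal G$. For $j=0$ and $l\ne\pm2$, equation \eqref{mode} reads
\[
(\p_\tau+b_l\p_X)\Sigma_{0,l}=h^{-2}\p_XG,\qquad b_l=h^{-3}(4-l^2),\qquad G=\tfrac12(U^2)_{0,l}-h^3\Sigma_{0,l}'' .
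\]
Let $\chi(\tau)$ be smooth, vanish near $-1$, and equal $1$ for $\tau\ge0$. On $\tau\ge0$ the last equation follows from
\[
\Sigma_{0,l}=\frac h{4-l^2}\Big(\chi G-\int_{-1}^\tau(\chi G)_\tau\big(\tau',X-b_l(\tau-\tau')\big)\,d\tau'\Big),
\]
which we impose instead. On functions vanishing near $-1$, the integral operator commutes with $\p_\tau$ and $\p_X$. Since $w$ is nondecreasing, it preserves $\cO(w)$. So this equation also has the form $\Sigma_{0,l}=h\mathcal G$.

The whole system is thus $\mathcal P(Z):=\mathcal F(Z)-h\mathcal G(Z)=0$. Here $\mathcal F$ consists of the left sides of \eqref{red} and \eqref{perp}, together with $\Sigma$.

\emph{Step 2: the linearized system.} Complete the solution in Lemma \ref{lem:unst} to $Z^0=\cO(1)$ with $\mathcal F(Z^0)=0$, and let $\mathcal L=D\mathcal F(Z^0)$. The same lemma gives $Z^1=\cO(\varpi)$ with $\mathcal LZ^1=0$, whose first component is $\varpi\alpha^1$.

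We claim that $\mathcal LZ=Y$ has a solution $Z=\cO(w)$ whenever $Y=\cO(w)$. Since $\mathsf M(\tau\alpha^0)=e\tau I$, the pair $(\zeta,M)$, with $M=\mathsf M(\alpha)$, must solve a finite-dimensional linear ODE with constant coefficients and forcing $\cO(w)$. Divide by $w$, which shifts the spectrum by $0$ or $-\gamma$. Integrate from $\tau_*$ on the generalized eigenspaces whose eigenvalue has positive real part, and from $-1$ on the others. This gives a solution $(\zeta,M)=\cO(w)$.

Next use a fixed right inverse of $\mathsf M$ to choose $\alpha(-1)$ with $\mathsf M(\alpha(-1))=M(-1)$, and integrate the equation for $\alpha$. Then $\alpha=\cO(w)$ and $\mathsf M(\alpha)=M$ for all $\tau$. The components $\psi^\perp$ and $\Sigma$ are given explicitly. This proves the claim.

\emph{Step 3: iteration.} If $Z=Z^0+\cO(h)$ and $Y=\cO(w)$ with $w\le h$, then
\[
\mathcal P(Z+Y)=\mathcal P(Z)+\mathcal LY+\cO(hw).
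\]
Each use of Step 2 therefore improves an error by a factor $h$. Starting from $Z^0$, finitely many corrections give $Z=Z^0+\cO(h)$ with $\mathcal P(Z)=\cO(h^{A'})$.

Next, $\mathcal P(Z+hZ^1)-\mathcal P(Z)=\cO(h^2\varpi)$. Correcting this difference in the same way gives
\[
\tilde Z=Z+hZ^1+\cO(h^2\varpi),\qquad\mathcal P(\tilde Z)=\cO(h^{A'}).
\]
On $[0,\tau_*]$, both profiles satisfy \eqref{mode} up to $\cO(h^{A'-C})$. They differ by $\cO(h\varpi)$, and $\varpi(0)=h^{A'}$. At $\tau_*$, their $(0,2)$ modes differ by $h^2\alpha^1+\cO(h^3)$, and their other modes with $l=2$ differ by $\cO(h^4)$.

\emph{Step 4: rescaling.} Apply the symmetry $u\mapsto\lambda^{-2}u(t/\lambda^3,x/\lambda,y/\lambda)$ to both approximate solutions, and call the results $u_1,u_2$. They are $2\pi$-periodic in $y$, because $\mu/\lambda=k$. Up to constants and powers of $\log k$,
\[
t_*=\lambda^3h\tau_*\les k^{(5\beta-1)/2},\qquad\|u_j\|_{H^s}\les k^{s-3\beta/2},\qquad\|\p_x(d^2)\|_{H^s}\les kh^2\lambda^{-2}k^{s-3\beta/2}.
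\]
Both displayed exponents are negative by the choice of $\beta$, and $kh^2\le1$.

Passing from the profiles to the norms $H^m$ and $H^{m+1}$ costs a power of $k$ that is independent of $A'$. This gives the bound for $u_j$ in $H^{m+1}$ and, for $A'$ large, the bounds for $\cR(u_j)$ and $d(0)$. Finally, pairing $d(t_*)$ with the rescaling of $\alpha^1(X)e^{2i\mu y}$ gives $\|d(t_*)\|_{H^{-m}}\ge k^{-C_0}$ for large $k$, with $C_0$ independent of $A'$.\qed

\end{document}
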